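\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{mainclly}[maintheorem]{Corollary}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}

\title{Minimality of strong unstable laminations and basins of
quasi-attractors for arbitrary center bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A {\em strong unstable direction} is a uniformly expanded bundle
which dominates a complementary one.
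We show that, for a $C^1$ generic diffeomorphism, the forward orbit of
every strong unstable disc in a trapping region with such a direction
accumulates on an entire quasi-attractor.
Nothing is assumed about the dimension or the splitting of the other
directions.
In particular, both strong foliations of a generic transitive partially
hyperbolic diffeomorphism are dynamically minimal.
We deduce that the $\omega$-limit set of Lebesgue almost every point of
the region is one of finitely many quasi-attractors, and that the
basins are stable in measure, as in a conjecture of Palis.
\end{abstract}

\section{Introduction}

This paper deals with $C^1$ generic diffeomorphisms having a strong
unstable direction. We prove that their quasi-attractors are exactly
the minimal compact invariant unions of strong unstable leaves.
Thus no leaf can stay away from the quasi-attractors, and this implies
that their basins have full volume.
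The remaining directions may have any dimension and need not split.

We first fix the terminology.
Let $M$ be a closed Riemannian manifold of dimension $d$.
A property is {\em generic} in an open subset of $\Diff^1(M)$ if it
holds on a residual subset of it.
A nonempty open set $U$, possibly equal to $M$, is a
{\em trapping region} of $f$ if $f(\overline U)\subset U$.
A {\em quasi-attractor} is a compact invariant chain transitive set
which is an intersection of trapping regions.
Its {\em basin} consists of the points whose $\omega$-limit set it
contains.
The {\em homoclinic class} of a hyperbolic periodic orbit is the
closure of its transverse homoclinic points.

We denote by $\cS(U)$ the open set of those $f$ for which $U$ is a
trapping region and $\bigcap_{t\geq0}f^t(U)$ has a dominated splitting
$E\oplus E^u$, with $E^u$ nontrivial and uniformly expanded.
The bundle $E^u$ is tangent to the {\em strong unstable leaves}.
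A {\em strong unstable disc} is an open disc in one of them.
A {\em lamination} is a nonempty compact invariant union of leaves.
It is {\em dynamically minimal} if it contains no other lamination.

Our starting point is a theorem of Carballo and Morales \cite{CM}.
It says that a $C^1$ generic system with finitely many homoclinic
classes has finitely many attractors, with an open and dense union of
basins. They proposed it as a step towards the conjecture of Palis
\cite{Pa} on the finitude of attractors.
The conjecture asks for more: there is no hypothesis on the homoclinic
classes, the basins should have total probability, and they should be
stable in measure.
The general results in this direction, due to Morales and Pacifico
\cite{MP} and to Bonatti and Crovisier \cite{BC}, describe a residual
set of points, which may have zero volume.
Moreover, Bonatti, Li and Yang \cite{BLY} found an open subset of some
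$\cS(U)$ whose generic elements have no attractor.
One must therefore work with quasi-attractors.

The usual way to reach almost every point is to control {\em every}
strong unstable leaf. This has been done when the center bundle is
one-dimensional. Bonatti, D\'\i az and Ures \cite{BDU} obtained the
minimality of one strong foliation for an open and dense set of
robustly transitive partially hyperbolic diffeomorphisms of
$3$-manifolds.
Crovisier, Potrie and Sambarino \cite{CPS} proved the finitude of
minimal laminations and of quasi-attractors.
Building on work of Avila, Crovisier and Wilkinson \cite{ACW},
Crovisier and Potrie \cite{CP} recently showed that generically these
laminations are the quasi-attractors.
These arguments use that the center direction is ordered.
They do not apply to the examples of \cite{BLY}, nor to perturbations
of the product of an Anosov map by the identity of a surface.
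Our main result has no restriction on the center.

\begin{maintheorem}
\label{thm-main}
For a generic $f\in\cS(U)$, the dynamically minimal laminations in $U$
are exactly the quasi-attractors in $U$.
They form a finite collection $\Lambda_1,\dots,\Lambda_m$ of homoclinic
classes, and:
\begin{enumerate}
\item
the closure of the forward orbit of any strong unstable disc contains
some $\Lambda_i$;
\item
for Lebesgue almost every $x\in U$, the set $\omega(x)$ is one of the
$\Lambda_i$.
\end{enumerate}
\end{maintheorem}

The first item of the next corollary applies to both strong foliations
of a partially hyperbolic diffeomorphism.
The second is a version in measure of the stability of basins obtained
in \cite{CM}.

\begin{mainclly}
\label{cll}
Let $f$ be generic in $\cS(U)$.
\begin{enumerate}
\item
If $U=M$ and $f$ is transitive, then the forward orbit of every strong
unstable disc is dense in $M$.
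\item
For every small $\epsilon>0$ and every $C^2$ diffeomorphism $g$ which
is $C^1$ close enough to $f$, almost every $x\in U$ has $\omega_g(x)$
within Hausdorff distance $\epsilon$ of some $\Lambda_i$.
The volume of the set of points attached in this way to $\Lambda_i$ is
$\epsilon$-close to that of the basin of $\Lambda_i$ in $U$.
\end{enumerate}
\end{mainclly}

Both results follow from a closing property for leaves.

\begin{maintheorem}
\label{thm-key}
A generic $f\in\cS(U)$ has a finite union $\cP$ of hyperbolic periodic
orbits which meets the closure of the forward orbit of every strong
unstable disc.
\end{maintheorem}

Theorem \ref{thm-key} is proved in three steps.
A random perturbation makes every leaf contain a Cantor set of orbits
along which the derivative splits into dominated lines
(Section \ref{s-dom}).
Further perturbations arrange that, along some of these orbits, each
line is either expanded or leads to the stable manifold of a periodic
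orbit (Section \ref{s-cap}).
Finally, small translations along the expanded lines allow us to pass
from discs of dimension $k+1$ to discs of dimension $k$
(Section \ref{s-key}).
The idea of selecting an orbit with good center behavior in each leaf
goes back to the property SH of Pujals and Sambarino \cite{PS}.
The first step is a nonlinear counterpart of Millionshchikov's theorem
on the density of integrally separated linear systems \cite{Mi}.

We point out what is not proved. We obtain the density of the orbit of
each leaf, whereas \cite{CP} obtains, for one-dimensional center, the
density of the leaf itself. Our minimality statement is generic and not
robust. We treat diffeomorphisms only, and we do not construct physical
measures.

\section{Proof of Theorem \ref{thm-main} and Corollary \ref{cll}}

The statements are local in $f$. After replacing $U$ by an iterate and
adapting the metric, we may work in an open set $\cU\subset\cS(U)$ with
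the following properties.
There are constants $\lambda>1$, $A\geq2$ and a cone field $\cC$ around
$E^u$ on $\overline U$ such that each $g\in\cU$ has
$\|Dg^{\pm1}\|\leq A$, preserves $\cC$ strictly, and expands its
vectors by $\lambda$.
The same holds for short chords in $\cC$, and for a slightly larger
cone field.

We read small objects in exponential charts and compare nearby tangent
spaces by parallel transport.
Discs are Lipschitz graphs, and a disc is tangent to a cone if its
chords lie in the cone.
A {\em $u$-disc} is a disc of dimension $\dim E^u$ tangent to $\cC$.
Cone criteria, graph transforms and bounded distortion for $C^2$ maps
are used in their standard forms; see \cite{BDV}.

Let $D$ be a $u$-disc. Its iterates grow and approach the leaves.
So the points whose entire leaf lies in
$\bigcap_T\overline{\bigcup_{t\geq T}f^t(D)}$ form a lamination.
Consequently,
\begin{equation}
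\label{e-lam}
\overline{\textstyle\bigcup_{t\geq0}f^t(D)}
\quad\text{contains a dynamically minimal lamination.}
\end{equation}
In particular, such a lamination is transitive.

We recall three properties of a generic $f$ from \cite{BC}.
Its periodic orbits are hyperbolic.
A chain class containing a periodic orbit is a homoclinic class.
If there are pseudo-orbits from $z$ to $y$ with arbitrarily small
jumps, then there are true orbit segments from arbitrarily near $z$ to
arbitrarily near $y$.

We also use Hayashi's connecting lemma \cite{WX}.
Given a nonperiodic point $z$ and a neighborhood of $f$, there are $N$
and arbitrarily small neighborhoods $W'\subset W$ of $z$ with the
following property.
Suppose that $p,q$ lie outside $\bigcup_{j=0}^Nf^j(W)$, and that the
forward orbit of $p$ and the backward orbit of $q$ meet $W'$.
Then a perturbation in the given neighborhood, supported in this union,
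puts $q$ on the forward orbit of $p$.

The next lemma is known; compare \cite{CMP,CP}.

\begin{lemma}
\label{l-qa}
For generic $f$, a dynamically minimal lamination $\Lambda$ containing
a periodic orbit $P$ is a quasi-attractor.
\end{lemma}

\begin{proof}
The closure of the union of the leaves through $P$ is $\Lambda$.
This closure depends lower semicontinuously on the diffeomorphism, so
we may assume that $f$ is a point of continuity.
Since $\Lambda$ is transitive, it suffices to show that no
$y\notin\Lambda$ is chain attainable from $\Lambda$.
Otherwise $y$ is chain attainable from a nonperiodic point $z$ in a
leaf through $P$.
Apply the connecting lemma at $z$, with $p=f^{-1}(z)$ and $q$ close to
$y$. For small $W$, the perturbation does not affect a neighborhood of
the closure of the backward orbit of $p$.
Hence $q$ belongs to a leaf through $P$ for the new map.
This contradicts the continuity.
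\end{proof}

For open sets $U',W\subset U$, let $\cO(U',W)$ be the set of $g\in\cU$
such that $U'$ is a trapping region and every $u$-disc in $U'$ has an
iterate meeting $W$.
Small discs grow to a definite radius, and discs of a fixed radius form
a compact family. Hence $\cO(U',W)$ is open.

\begin{lemma}
\label{l-leb}
If $g\in\cO(U',W)$ is $C^2$, or is generic in this set, then almost
every point of $U'$ has an iterate in $W$.
\end{lemma}

\begin{proof}
Let $g$ be $C^2$ and let $D\subset U'$ be a smooth $u$-disc.
Suppose that a compact set $S$ of positive measure in the interior of
$D$ consists of points which never enter $W$.
Fix a small $\rho$. Take a maximal family of disjoint balls of radius
$\rho$ in $g^t(D)$ centered in $g^t(S)$. The doubled balls cover
$g^t(S)$.
By compactness, a definite proportion of each ball enters $W$ in
bounded time.
By bounded distortion, the preimages of the balls contain a subset of
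$D\setminus S$ whose measure is bounded below independently of $t$.
This is impossible, because these preimages converge to $S$.
Fubini's theorem gives the result for $C^2$ maps.
The volume of the set of points which never enter $W$ is upper
semicontinuous in $g$, so it also vanishes generically.
\end{proof}

{\flushleft{\bf Proof of Theorem \ref{thm-main}: }}
Take $f$ satisfying the above generic properties and Theorem
\ref{thm-key}. We require Lemma \ref{l-leb} for all finite unions
$U',W$ of elements of a countable basis.
Each dynamically minimal lamination contains an orbit of $\cP$.
So there are finitely many of them, and each is a quasi-attractor and a
homoclinic class.
Conversely, a quasi-attractor is a lamination and distinct
quasi-attractors are disjoint, so it is one of them.
Item 1 is (\ref{e-lam}).

Let $W_1,\dots,W_m$ be arbitrarily small disjoint trapping
neighborhoods of the $\Lambda_i$.
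By (\ref{e-lam}), $f$ belongs to $\cO(U,\bigcup W_i)$.
It also belongs to $\cO(W_i,W)$ for every open set $W$ meeting
$\Lambda_i$.
Apply Lemma \ref{l-leb}, and recall that $f$ preserves null sets.
For almost every $x$, the set $\omega(x)$ is contained in some
$\Lambda_i$, and the orbit of $x$ visits each such $W$ infinitely
often. This proves item 2.
\qed
\bigskip

{\flushleft{\bf Proof of Corollary \ref{cll}: }}
If $f$ is transitive then $M$ is its only quasi-attractor, which gives
item 1.
For item 2, take the $W_i$ inside the $\epsilon/2$-neighborhoods of the
$\Lambda_i$, and cover each $\Lambda_i$ by finitely many small balls
$W$. The finitely many conditions used in the last proof are open, and
Lemma \ref{l-leb} applies to $g$.
The volume of the set of points entering $W_i$ is lower semicontinuous
in $g$, and for $f$ these volumes add up to that of $U$.
So each of them is continuous at $f$.
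\qed

\section{Domination along selected orbits}
\label{s-dom}

We write $a_1(B)\geq\dots\geq a_d(B)$ for the singular values of $B$.
A {\em state} is a pair $(y,\xi)$, where $y\in\overline U$ and
$\xi=(V_1\subset\dots\subset V_d)$ is a complete flag of $T_yM$ with
$V_1\subset\cC$.
Suppose that small numbers $s,\eta$ and a finite set of states are
given.

An arc is {\em admissible} for $(y,\xi)$ if, in the chart at $y$, it is
the graph of an $\eta$-Lipschitz map over the centered segment of
length $s$ of $V_1$, whose value at $0$ has norm at most $\eta s$.
An {\em admissible $k$-disc of width $\rho$} consists of an admissible
arc and an $\eta$-Lipschitz graph containing it, defined over the
$\rho$-neighborhood in $V_k$ of the projection of the arc.
For fixed $k$ and $\rho$ these discs form a compact family, which does
not depend on the diffeomorphism.

Given an open set $\cU_0$ and an integer $n$, a {\em passage} consists
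of two states $(y,\xi)$, $(y',\xi')$ and a compact set $\Omega$ near
$y$ with the following property.
For $g\in\cU_0$, at all points of a fixed neighborhood of $\Omega$, and
for every $k<d$, the map $Dg^n$ sends the $2\eta$-ball around $V_k$ in
the Grassmannian into the $\eta/2$-ball around $V'_k$, and contracts it
by a factor $1/10$.
We also require $Dg^n$ to be so nearly constant on this neighborhood
that $g^n$ sends $\eta$-Lipschitz graphs over $V_k$ to
$\eta/2$-Lipschitz graphs over $V_k'$.

\begin{prop}
\label{p-dom}
Every nonempty open subset of $\cU$ contains a nonempty open set
$\cU_0$ for which there are $n,s,\eta$ and finite sets of states and
passages such that, for every $g\in\cU_0$:
\begin{enumerate}
\item
every strong unstable disc has an iterate containing an admissible
$1$-disc;
\item
every admissible arc contains two disjoint subarcs, its {\em children},
whose images by $g^n$ are admissible. Each child lies, at a definite
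distance from the boundary, in the set $\Omega$ of a passage joining
the corresponding states.
\end{enumerate}
\end{prop}

To prove it we need a family of perturbations and two lemmas.
For small $r$, choose a maximal $r/2$-separated set $c_1,\dots,c_q$ in
$M$. The {\em cell} of $x$ is determined by the least index $a=a(x)$
with $d(x,c_a)<r$. The {\em wall} of width $w$ is the open set
\[
Z(r,w)=\{x:\ |d(x,c_a)-r|<wr\ \text{for some }a\}.
\]
Let $G_a$ be linear maps of $T_{c_a}M$ with $\|G_a-I\|\leq\tau$.
Take bump functions $\psi_a$ passing from $1$ to $0$ across the shell
of $c_a$, and put $\chi_a=\psi_a\prod_{b<a}(1-\psi_b)$.
Glue the vector fields $v\mapsto(G_a-I)v$, read in the charts at the
$c_a$, by means of the $\chi_a$, and compose with the exponential map.
When $\tau/w$ is small this gives a diffeomorphism $h_G$ with
\begin{equation}
\label{e-h}
d_{C^0}(h_G,\mathrm{id})\leq C\tau r,\qquad
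d_{C^1}(h_G,\mathrm{id})\leq C\tau/w .
\end{equation}
Outside the wall, $h_G(x)$ depends only on $G_{a(x)}$, and
$Dh_G(x)=G_{a(x)}+O(r)$.
Here $C$ depends only on $M$.

We will use the following elementary fact.
If an arc of length at most $r$ lies within $wr$ of a segment and is a
Lipschitz graph over it, then its part in $Z(r,w)$ is covered by $C$
arcs of length $C\sqrt w\,r$.
The {\em oscillation} of an arc or a disc is the largest angle between
its tangent spaces.

\begin{lemma}
\label{l-wall}
Let $f\in\cU$ be smooth. There are $\beta,N_0,w$ such that, for small
$r$ and $s=\beta r$, the following holds.
Every arc of length $s$ tangent to $\cC$, with oscillation at most $w$,
contains two points $x_0,x_1$, at distance at least $s/10$ from each
other and from the ends, such that $f^j(x_i)$ is at distance at least
$20s\lambda^{j-N_0}$ from the spheres $\partial B(c_a,r)$ for
$0\leq j<N_0$.
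\end{lemma}

\begin{proof}
If $w$ is small in terms of $\beta$ and $N_0$, the first $N_0$ iterates
of the arc are almost segments, with almost constant stretching.
The $j$-th one has length at least $s\lambda^j$.
So the proportion of points excluded at time $j$ is at most
$C(\beta\lambda^{j-N_0})^{1/2}\max\{1,(\beta\lambda^j)^{-1}\}$.
The sum over $j$ is at most
$C\beta^{1/2}+C\beta^{-1/2}\lambda^{-N_0/2}$.
Choose first $\beta$ small and then $N_0$ large.
\end{proof}

We take $\lambda^{N_0}\geq1000$, $w\ll\beta\lambda^{-N_0}$, and then
$\tau$ very small. Let $g=f\circ h_G$.
The preimage of the ball of radius $10s$ around $g^{N_0}(x_i)$, taken
in the image of the arc or of a $u$-disc containing it, has the
following property: each of its first $N_0$ iterates lies in a single
cell and avoids $Z(r,2w)$.
The points $x_i$ are chosen without looking at the $G_a$.

For a linear map $B$ and a subspace $V$, let $\kappa(B,V)$ be the norm
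of the derivative at $V$ of the action of $B$ on the Grassmannian.
The next lemma is a variant of results of \cite{AFGQ,BDQ} on gaps
between singular values. We give a short proof.

\begin{lemma}
\label{l-gap}
Let $G_0,G_1,\dots$ be independent and uniformly distributed in the
Hilbert--Schmidt ball of small radius $\tau$ around $I$.
There is $c>0$ such that, for matrices with $\|B_j^{\pm1}\|\leq A$ and
any flag $(V_k)$, the product $B=B_{m-1}G_{m-1}\cdots B_0G_0$ satisfies
$\kappa(B,V_k)\leq e^{-cm}$ for all $k<d$ with probability tending to
$1$ as $m\to\infty$. The convergence is uniform in the $B_j$ and the
flag.
\end{lemma}

\begin{proof}
Let $L_k$ be the logarithm of the Jacobian of $B$ on $V_k$, with
$L_0=0$. Put
\[
D_k=\log\|\wedge^kB\|-L_k\geq0,\qquad
\Delta_k=2L_k-L_{k-1}-L_{k+1}.
\]
The map induced on $\R^d/V_k$ has norm at most
$\|\wedge^{k+1}B\|e^{-L_k}$, and $(B|V_k)^{-1}$ has norm at most
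$\|\wedge^{k-1}B\|e^{-L_k}$. Hence
\[
\log\kappa(B,V_k)\leq D_{k-1}+D_{k+1}-\Delta_k .
\]

Condition on $G_1,\dots,G_{m-1}$. Then $e^{-D_k}$ is bounded below by
the modulus of a polynomial in $G_0$ which ranges in a compact family
of nonzero polynomials.
So $\mathbb P(D_k>t)\leq Ce^{-\alpha t}$ for some $\alpha>0$.
As $\log\|\wedge^kB\|$ is concave in $k$, we have $\Delta_k\geq-2D_k$.
Therefore
\begin{equation}
\label{e-tail}
\mathbb P(\Delta_k<-2t)\leq Ce^{-\alpha t}.
\end{equation}
It remains to show that $\Delta_k$ is typically of order $m$.

Fix $k$ and a smooth function $0\leq\psi\leq1$, compactly supported in
the open ball, with mean at least $1/2$.
Let $(V_i^j)_i$ be the image of the flag after $j$ steps, and let
$\Pi_j$ be the orthogonal projection onto $V_k^j\cap(V_{k-1}^j)^\perp$.
For small $b>0$, consider the transformation $\Phi$ which replaces each
$G_j$ by $G_j\exp(-b\psi(G_j)\Pi_j)$.
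It does not change the flags, so it is a bijection of the product of
the balls. It decreases $\Delta_k$ by $b\sum_j\psi(G_j)$.
Its Jacobian is a product $J=\prod J_j$, where $J_j=1+O(b)$ has mean
$1$ conditionally on $G_0,\dots,G_{j-1}$.
Hence $\mathbb E(J^{-1})\leq(1+Cb^2)^m$.
Let $\mathcal E$ be the event that $\Delta_k\leq bm/8$ and
$\sum\psi(G_j)\geq m/4$.
The Cauchy--Schwarz inequality and (\ref{e-tail}) give
\[
\mathbb P(\mathcal E)^2\leq\mathbb P(\Phi(\mathcal E))\,
\mathbb E(J^{-1})\leq Ce^{-\alpha bm/16}(1+Cb^2)^m .
\]
This tends to zero if $b$ is small.
The law of large numbers for $\sum\psi(G_j)$ finishes the proof.
\end{proof}

{\flushleft{\bf Proof of Proposition \ref{p-dom}: }}
Take a smooth $f$ in the given open set, and constants as above.
Let $n$ be a large multiple of $N_0$; the radius $r$ is chosen last.
Let the $G_a$ be independent with the law of Lemma \ref{l-gap}, and put
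$g=f\circ h_G$.

\medskip
{\em Candidates.}
Fix a state $(y,\xi)$ and the centered geodesic segment of length $s$
tangent to $V_1$.
Lemma \ref{l-wall} gives two subarcs whose images by $g^{N_0}$ have
length $8s$. Keep the central part of length $s$ of one of these
images, and repeat until time $n$.
As the wall is avoided, all these arcs have oscillation tending to zero
with $r$.

Fix the first choice, make the next $\ell=\lceil5\log_2n\rceil$ choices
in all possible ways, and afterwards always take the first point.
We obtain $2^\ell$ subarcs of the initial segment, called
{\em candidates}, whose images by $g^n$ have length $8s$.
Chords in $\cC$ are expanded. So there is $n'=O(\log n)$ such that, at
all times from $n'$ to $n$, distinct candidates are at distance at
least $5\lambda r/(\lambda-1)$.

Two observations follow. At a given time $j'\geq n'$, a given cell
contains at most one candidate.
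Also, given $j<j'$, at most one candidate is in the same cell at times
$j$ and $j'$. Indeed, the distances $d_j,d_{j'}$ between points of two
such candidates would satisfy $\lambda d_j\leq d_{j'}\leq d_j+4r$.

A candidate is {\em successful} if the derivative $B$ of $g^n$ at its
center has $\kappa(B,V_k)\leq1/100$ for all $k<d$.
We perform $n^2$ trials. In each one we draw a candidate at random and
follow it, revealing the $G_a$ of the cells it visits.
The next cell is always determined by what has been revealed.
At most $n^3$ cells are revealed in all.
By the two observations, the conditional probability that a trial
meets an already revealed cell after time $n'$ is at most
$(n^4+n^2)2^{-\ell}<1/4$.
When this happens, continue with independent copies of the $G_a$.

Up to errors tending to zero with $r$, the derivative from time $n'$ to
time $n$ is then a product as in Lemma \ref{l-gap}, with
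$B_j=Df(f^{n'+j}(y))$.
The choice of orthonormal frames is irrelevant, since the law of the
$G_a$ is invariant under orthogonal conjugation.
The first $n'$ steps cost at most a factor $A^{2n'}$ in $\kappa$, which
is polynomial in $n$.
So each trial succeeds with conditional probability at least $1/2$.
The probability that one of the two first choices has no successful
candidate is thus at most $2^{1-n^2}$.

\medskip
{\em Choice of the $G_a$.}
Put $\eta=A^{-C_0n}$, with $C_0$ a large constant.
Take as states the points of an $\eta s/10$-net of $\overline U$, each
with an $\eta/10$-net of flags having $V_1\subset\cC$.
The event that a state fails depends only on the $G_a$ with $c_a$
within $CA^nr$ of $y,f(y),\dots,f^n(y)$.
So it is independent of all but $e^{Cn}$ of the other such events.
The Lov\'asz local lemma \cite{AS} says that events of probability at
most $p$, each independent of all but $D$ others, can all be avoided if
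$ep(D+1)\leq1$.
For large $n$ we thus find $g_0=f\circ h_G$ for which no state fails.
By (\ref{e-h}) it lies in the given open set.
Let $\cU_0$ be a very small neighborhood of $g_0$.

\medskip
{\em Children.}
Let $J$ be a successful candidate, $B$ its derivative, and $\Omega$ its
closed $10\eta s$-neighborhood.
If $C_0$ is large, the points near $\Omega$ visit the same cells as $J$
and avoid the wall, and $B$ is $1/20$-Lipschitz on the $2\eta$-balls
around the $V_k$.
For small $r$ and $\cU_0$, the derivative $Dg^n$ is as close to $B$ as
we wish near $\Omega$.
An admissible arc has a subarc in $\Omega$ running along $J$, whose
image has length at least $7s$.
Choose a state $(y',\xi')$ with $y'$ within $\eta s/10$ of the middle
of this image and $\xi'$ within $\eta/5$ of $B\xi$.
This defines a passage and a child.
The two first choices give two disjoint children, proving item 2.

\medskip
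{\em Leaves.}
A strong unstable disc has an iterate containing a disc of radius $s$.
Its oscillation is at most $w/2$, because $E^u_g$ is close to $E^u_f$
when $\tau$ is small.
Apply Lemma \ref{l-wall} to an arc through its center, and repeat.
For any $n_1$ fixed before $r$, we get a disc of radius $2s$ in an
iterate, each of whose last $n_1$ preimages lies in one cell and avoids
the wall. The derivative is almost constant on each of these preimages.
By the contraction of the cones around $E^u$, the oscillation of the
last disc is less than $\eta/10$ when $n_1$ is large.
So it contains an admissible $1$-disc.
\qed

\section{Stable manifolds and expanded directions}
\label{s-cap}

We keep the objects of Proposition \ref{p-dom}.
Iterating item 2, each admissible arc becomes the root of a binary
{\em tree} of subarcs, called {\em nodes}.
A node of depth $p$ is sent by $g^{pn}$ onto an admissible arc.
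Each infinite branch determines a point.

An orbit segment is {\em guided} if it follows consecutive passages.
The flag cones of these passages, and their images at intermediate
times, are called {\em the cones} along the segment.
By the cone criterion, $Dg$ has a dominated splitting into lines along
guided segments, with constants uniform in $\cU_0$.
In particular, for some $\gamma<1$,
\begin{equation}
\label{e-mult}
a_k(Dg^{t+t'}(x))\asymp a_k(Dg^t(x))\,a_k(Dg^{t'}(g^tx)),\qquad
\frac{a_{k+1}(Dg^t(x))}{a_k(Dg^t(x))}\leq C\gamma^t .
\end{equation}

Let $\Gamma(g)$ be the set of points whose entire orbit is guided.
It is compact and invariant, and it contains the $\omega$-limit set of
the point of any branch.
It depends upper semicontinuously on $g\in\cU_0$, even for the $C^0$
topology.
We write its splitting as $E_1\oplus\dots\oplus E_d$, where $E_1$ is the
strongest line, and we put $F_k=E_1\oplus\dots\oplus E_k$.

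\begin{prop}
\label{p-cap}
There are a nonempty open set $\cU_*\subset\cU_0$, a finite union
$\cP_g$ of hyperbolic periodic orbits depending continuously on
$g\in\cU_*$, and $\rho_*>0$ with the following property.
Let $g\in\cU_*$ and let $D$ be an admissible $k$-disc of any width.
If $D$ does not meet $W^s(\cP_g)$, then $k<d$ and each child of its arc
starts a branch $(I_p)$ such that:
\begin{enumerate}
\item
for large $p$, $g^{pn}(D)$ contains an admissible $k$-disc $D_p$ of
width $2\rho_*$ with arc $g^{pn}(I_p)$;
\item
$a_{k+1}(Dg^{pn})$ tends to infinity uniformly on $g^{-pn}(D_p)$.
\end{enumerate}
\end{prop}

We first show that branches can avoid walls which are much finer than
$s$. The length of an arc $I$ is denoted by $|I|$.

\begin{lemma}
\label{l-dist}
For every smooth $f\in\cU_0$ there is $C$ with the following property.
Let $g\in\cU_0$ and $e=d_{C^0}(f,g)$.
Let $I$ be an arc tangent to the cone, with $|I|\geq Ce$, whose iterates
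by $g$ follow passages until time $T$, and with $|g^TI|\leq2s$.
Then every subarc $J$ satisfies
\[
\frac{|g^TJ|}{|g^TI|}\leq C\,\frac{|J|+e}{|I|}.
\]
\end{lemma}

\begin{proof}
Enlarging $J$, we may assume $|J|\geq Ce$.
It suffices to look at the times when passages begin.
Let $I_p,J_p$ be the corresponding images, and use the charts centered
on the $g$-orbit of a point of $I$.
Let $B_p$ be the derivative of $f^n$ at the origin.
The chord $v_p$ of $J_p$ satisfies
\[
v_{p+1}=B_pv_p+O(|I_p||v_p|+e).
\]
At the last time take the scalar product with $V_1$, and pull it back by
$\varphi_p=\varphi_{p+1}\circ B_p$.
The $B_p$ preserve the $2\eta$-cones, so $\varphi_p$ does not vanish on
them. Hence $|\varphi_p(v)|\asymp\|\varphi_p\||v|$ for chords of $I_p$.
It follows that $\varphi_{p+1}(v_{p+1})/\varphi_p(v_p)$ is bounded away
from $0$ and $\infty$, and equals $1+O(|I_p|+e/|J_p|)$.
The lengths grow geometrically, so the errors have bounded sum.
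The same holds for the chord of $I_p$, and we divide the two estimates.
\end{proof}

An open set $Z$ is {\em thin} for $g$ if there are $t_0,L,B$, with
$B(2/3)^{L-1}\leq1/(2d)$, such that in every tree one can mark nodes of
depth at least $L$ as follows.
Each node has at most $B$ marked descendants $L$ levels below it.
The point $x$ of any branch without marked nodes has $g^t(x)\notin Z$
for $t\geq t_0$.

\begin{lemma}
\label{l-avoid}
Given at most $d$ thin sets, every tree has a branch whose point
eventually avoids all of them.
\end{lemma}

\begin{proof}
Let $N_p$ count the nodes of depth $p$ which are unmarked and have no
marked ancestor. Then $N_{p+1}\geq2N_p-\sum_iB_iN_{p+1-L_i}$, terms with
negative index being zero.
By induction, $N_{p+1}\geq(3/2)N_p$.
So there is an infinite branch without marks.
\end{proof}

\begin{lemma}
\label{l-thin}
For every smooth $f\in\cU_0$ there are $w,\tau_1>0$ such that, for all
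small $r$, the wall $Z(r,w)$ is thin for every $g\in\cU_0$ with
$d_{C^1}(f,g)<\tau_1$ and $d_{C^0}(f,g)<\tau_1r$.
\end{lemma}

\begin{proof}
Fix a time $t$. On each branch consider the first node $I$ of depth at
least $t/n$ such that $|g^tI|\leq r$.
Lemma \ref{l-dist}, applied to its parent, gives $|g^tI|\geq cr$, with
$c$ depending only on $f$.
As lengths grow by $\lambda$ at each step, a given node is obtained in
this way for a bounded number of times $t$.

The earlier iterates of $I$ are also shorter than $r$, so $Dg^n$ varies
on them by $O(\tau_1+r)$.
Each passage contracts directions by $1/10$.
Thus $g^tI$ has oscillation at most $w$ if $\tau_1$ and $r$ are small
and $t$ is larger than some $t_0$.
Its part in $Z(r,w)$ is then covered by $C$ arcs of length
$C\sqrt w\,r$.

By Lemma \ref{l-dist}, each descendant $J$ of $I$ lying $L$ levels below
it has $|g^tJ|\geq c'A^{-nL}r-\tau_1r$.
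This exceeds $C\sqrt w\,r$ if $w$ and $\tau_1$ are small in terms of
$L$. Mark those $J$ for which $g^tJ$ meets the wall.
Their number, summed over $t$, is bounded by a constant $B$ independent
of $L$. Choose $L$, then $w$, then $\tau_1$.
\end{proof}

We need two classical facts about a dominated splitting $E\oplus F$ with
$F$ uniformly expanded, in an adapted metric \cite{Go}.
Say that an orbit segment is {\em $\delta$-contracting} if
$\prod_{i<j}\|Df|E(f^ix)\|\leq e^{-\delta j}$ for every $j$ up to its
length. Let $\delta>0$ be small.
First, a point with a $\delta$-contracting forward orbit has a local
stable disc tangent to a narrow cone around $E$, whose radius depends
only on $f$ and $\delta$ \cite{ABC}.
Second, by the shadowing lemma of Liao and Gan \cite{Ga}, a
$\delta$-contracting segment whose ends are close enough is shadowed by
a periodic orbit, at a distance proportional to that between the ends.

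\medskip
{\flushleft{\bf Proof of Proposition \ref{p-cap}: }}
We construct nonempty open sets $\cU_0=\cU_1\supset\dots\supset\cU_d$,
open sets $Z_j,Y_j\subset M$, numbers $\rho_j>0$, and a growing finite
union $\cP_g$ of hyperbolic periodic orbits.
Let $X_k(g)$ be the maximal invariant subset of
$\Gamma(g)\setminus\bigcup_{j<k}(Z_j\cup Y_j)$.
For $g\in\cU_k$ and $j<k$ we require:
\begin{enumerate}
\item[(i)]
$Z_j$ is thin for $g$;
\item[(ii)]
$F_k$ is uniformly expanded on $X_k(g)$;
\item[(iii)]
if the forward orbit of $x$ is guided, $\omega(x)\subset X_j(g)$, and
$D$ is a $j$-disc centered at $x$ and tangent to the cone, then
$g^t(D)$ contains a disc of radius $\rho_j$ centered at $g^t(x)$ for all
large $t$. If moreover $\omega(x)$ meets $Y_j$, then $D$ meets
$W^s(\cP_g)$.
\end{enumerate}
Note that (ii) is an open condition, by (\ref{e-mult}) and the
semicontinuity of $X_k$. It holds for $k=1$, since $\cC$ is expanded.

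Suppose that $\cU_k$ is constructed, with $k<d$, and take a smooth
$f\in\cU_k$. Choose an adapted metric for the splitting on $X_k(f)$,
and a narrow cone field $\cC'$ around $F_k$ near this set.
There is a neighborhood $\cV\subset\cU_k$ of $f$ whose elements $g$
preserve and expand $\cC'$ near $X_k(g)$.
This gives $\rho_k$ and the first assertion of (iii) for all $g\in\cV$,
the discs being tangent to $\cC'$.
Take $w,\tau_1$ from Lemma \ref{l-thin}.
Take $\tau$ so small that the maps $f\circ h_G$ lie in $\cV$ and satisfy
the hypotheses of that lemma. Put $\delta=\tau/10$.

Consider the periodic points of $f$, with orbits near $X_k(f)$, which
are $\delta/2$-contracting for $E=E_{k+1}\oplus\dots\oplus E_d$.
Their stable discs have uniform size.
So we can cover the closure of this set of points by finitely many small
balls, each centered at one of them, with the following property: every
disc of radius $\rho_k$ tangent to $\cC'$ and centered in one of the
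balls crosses the corresponding stable disc, away from the boundaries.
Let $Y_k$ be the union of the balls, and add these periodic orbits to
$\cP$. Let $S$ be the closure of the forward orbits of the chosen stable
discs. Every point of $S$ has an iterate in $Y_k$.
Hence $S$ is disjoint from the maximal invariant subset $X'$ of
$X_k(f)\setminus Y_k$.

Every ergodic measure on $X'$ has exponent at least $-\delta$ along
$E_{k+1}$. Otherwise the points with a $\delta$-contracting forward
orbit would have positive measure.
By Poincar\'e recurrence and shadowing, some of them would be limits of
the above periodic points, and so would lie in $Y_k$.
It follows that, for any large $m$, we have
$a_{k+1}(Df^m)\geq e^{-3\delta m}$ on a neighborhood $O$ of $X'$.
We take $\overline O$ disjoint from $S$.

Put $G_a=(1+\tau)I$ if $c_a\in O$, and $G_a=I$ otherwise.
Let $g_1=f\circ h_G$ and $Z_k=Z(r,w)$, with $r$ very small.
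Then $g_1=f$ near $S$, so the chosen stable discs are unchanged.
This gives (iii) for $j=k$ and all $g$ near $g_1$.
Lemma \ref{l-thin} gives (i).
As $r\to0$, the set $X_{k+1}(g_1)$ enters any neighborhood of $X'$.
It avoids the wall, so on this set
\[
a_{k+1}(Dg_1^m)\geq\tfrac12(1+\tau)^me^{-3\delta m}.
\]
The right side is large when $m$ is large, and (\ref{e-mult}) gives (ii)
for $k+1$. Let $\cU_{k+1}$ be a small neighborhood of $g_1$.
This completes the induction.

By (ii), $X_d(g)$ is a finite union of sources.
Shrinking $\cU_d$ to a set $\cU_*$, we may assume that it is contained
in the continuation of finitely many sources, which we add to $\cP$.

Now let $D$ be as in the statement, and fix a child of its arc.
By Lemma \ref{l-avoid} it contains the point $x$ of a branch with
$\omega(x)$ disjoint from all the $Z_j$.
Let $j$ be the largest index with $\omega(x)\subset X_j(g)$.
If $j=d$, then $x$ belongs to a source of $\cP_g$.
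If $j<d$, then $\omega(x)$ meets $Y_j$; when $j\leq k$, applying (iii)
to a $j$-dimensional slice of $D$ shows that $D$ meets $W^s(\cP_g)$.
So, under our hypothesis, $k<d$ and $\omega(x)\subset X_{k+1}(g)$.

Choose $p_0$ with $2s\lambda^{-p_0n}<\rho_k/2$.
By (iii), for large $p$ the image of $I_p$ at time $(p-p_0)n$ lies well
inside a disc of radius $\rho_k$ contained in the image of $D$.
Following a thin neighborhood of it through the last $p_0$ passages
gives item 1, with a constant $\rho_*$ independent of $g$ and $D$.
The preimages of $D_p$ shrink exponentially to the orbit of $x$, along
which $E_{k+1}$ is eventually expanded. This gives item 2.
\qed

\section{Proof of Theorem \ref{thm-key}}
\label{s-key}

Let $\cG_k(\delta)$ be the set of $g\in\cU_*$ such that every admissible
$k$-disc of width $\rho_*$ has an iterate at distance less than $\delta$
from $\cP_g$. It is open by compactness.
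Proposition \ref{p-cap} shows that $\cG_d(\delta)=\cU_*$.
It also shows that if $g\in\bigcap_\delta\cG_k(\delta)$, then $\cP_g$
meets the closure of the forward orbit of every admissible $k$-disc,
whatever its width.

\begin{prop}
\label{p-spread}
Let $k<d$. If $\cG_{k+1}(\delta)$ is dense in $\cU_*$ for every
$\delta$, then so is $\cG_k(\delta)$.
\end{prop}

{\flushleft{\bf Proof of Theorem \ref{thm-key}: }}
By induction, $\bigcap_\delta\cG_1(\delta)$ is residual in $\cU_*$.
Its elements satisfy the theorem, by item 1 of Proposition \ref{p-dom}.
The result follows because every nonempty open subset of $\cU$ contains
such a set $\cU_*$.
\qed
\bigskip

To prove the proposition we need a shadowing estimate.

\begin{lemma}
\label{l-track}
Let $f\in\cU_0$ be smooth and let $z_t=f^t(z)$, $0\leq t\leq T$, be a
guided segment. Fix $0\leq j<d$, put $\alpha_t=a_{j+1}(Df^t(z))$, and
suppose that $\alpha_{t'}/\alpha_t\geq C_1^{-1}\mu^{t'-t}$ for
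$t\leq t'$, where $\mu>1$.
Let $D$ be a $j$-disc tangent to the cone and centered within $e_0$ of
$z$. Let $g_t$ be continuous maps within $e_{t+1}$ of $f$ near $z_t$.
If
\[
\zeta=\alpha_T\sum_{t=0}^T e_t/\alpha_t
\]
is small, then some $x_0\in D$ has an orbit $x_{t+1}=g_t(x_t)$ with
$d(x_t,z_t)\leq C\zeta\alpha_t/\alpha_T$.
The constants depend only on $f,C_1,\mu$, and the disc and the maps are
only needed within twice these distances.
\end{lemma}

\begin{proof}
In the charts at the $z_t$ we must solve
$u_{t+1}=Df(z_t)u_t+q_t(u_t)$, where $|q_t(u)|\leq C|u|^2+e_{t+1}$.
Use the dominated splitting along the segment into a fast bundle of
dimension $j$ and a slow one.
From time $t$ to time $t'>t$, slow vectors grow at most by
$C\alpha_{t'}/\alpha_t$, and fast vectors at least by
$C^{-1}\alpha_{t'}/\alpha_t$.

Given a sequence $(u_t)$, define a new one by solving the linear
equation with the terms $q_t(u_t)$.
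Solve for the fast part backwards, with value $0$ at time $T$.
Then solve for the slow part forwards, with initial value on $D$, which
is a Lipschitz graph over the fast space.
The new sequence is bounded by
$C\alpha_t\bigl(e_0+\sum_i|q_i(u_i)|/\alpha_{i+1}\bigr)$.
If $|u_t|\leq K\zeta\alpha_t/\alpha_T$ for all $t$, this is at most
$C(\zeta+K^2\zeta^2)\alpha_t/\alpha_T$, because
$\sum\alpha_i\leq C\alpha_T$.
For $K$ large and $\zeta$ small, Brouwer's theorem gives a fixed point.
\end{proof}

We also use the topological towers of \cite{BC}.
There is $C_d$ such that, if $f$ is Kupka--Smale and a compact set has
no periodic point of period at most $C_dN$, then there is an open set
$W$, disjoint from $f(W),\dots,f^N(W)$, which every point of the compact
set enters within $C_dN$ iterates.

\medskip
{\flushleft{\bf Proof of Proposition \ref{p-spread}: }}
Take $f_0\in\bigcap_{\delta'}\cG_{k+1}(\delta')$, and let $O$ be the
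$\delta/2$-neighborhood of $\cP_{f_0}$.
We will find, arbitrarily close to $f_0$, a diffeomorphism for which
every admissible $k$-disc of width $\rho_*$ has an iterate meeting $O$.

\medskip
{\em Blocks.}
Apply Proposition \ref{p-cap} to $f_0$, and use compactness.
We get a small neighborhood $\cV$ of $f_0$ and constants $c_0,c_1,T_0$
such that each admissible $k$-disc $D$ of width $\rho_*$ has one of the
following properties for all $g\in\cV$.
\begin{enumerate}
\item[(a)]
$D$ is {\em terminal}: it contains a point $z$ such that some iterate of
$B(z,c_1)$ by $g$ is contained in $O$.
\item[(b)]
Its arc contains two disjoint nodes, each with a time $t\leq T_0$, such
that $g^t(D)$ contains an admissible disc of width $\rho_*$ whose arc is
the image of the node. Moreover $a_{k+1}(Dg^t)$ exceeds a prescribed
large constant on the $c_0$-neighborhood of the preimage of this disc.
\end{enumerate}
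We call each of the two transitions in (b) a {\em block}.
We can take the blocks long.
Then, by domination, the same passages give a block for any admissible
disc of width $\rho_*$ whose arc passes within $c_0$ of the node.

A {\em chain} is a succession of blocks.
By (\ref{e-mult}), $a_{k+1}$ grows at a uniform exponential rate along
chains.
Hence there is $\rho'>0$ such that any $(k+1)$-disc tangent to the cone
and containing the first disc of a chain produces, after enough blocks,
admissible $(k+1)$-discs of width $\rho'$ around the arcs of the chain.
By the choice of $f_0$, after shrinking $\cV$ and $c_1$, all admissible
$(k+1)$-discs of width $\rho'$ are terminal.

\medskip
{\em Constants.}
Fix a smooth Kupka--Smale $f\in\cV$.
From now on $C$ may depend on $f$ and $\cV$, but not on the following
constants, which are chosen in this order.
\begin{itemize}
\item
$\tau$ is so small that $C\tau$-perturbations of $f$ lie in $\cV$.
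\item
$\theta$ is a small multiple of $\tau$.
\item
$K$ is an integer larger than $(C/\theta)^d$.
\item
$R$ is large in terms of $K$, and $N$ is large in terms of $\theta$ and
$R$.
\end{itemize}
Let $W$ be a tower of height $N$ for the complement of a small
neighborhood of the points of period at most $C_dN$.
Choose compact sets $W_0\subset\operatorname{int}W_1$ and
$W_1\subset\operatorname{int}W_2$, with $W_2\subset W$, such that every
point of that complement enters $\operatorname{int}W_0$ within $C_dN$
iterates. Finally let $r$ be very small.

Call $g\in\cV$ {\em allowed} if $g=f$ outside $W_2$ and
$d_{C^0}(f,g)\leq2A\tau r$.
Consider the points $x$ where $Df^N(f^{-N}x)$ has $a_1\geq2a_2$ and
$a_k\geq2a_{k+1}$.
Let $\ell(x)\subset F(x)$ be spanned by its first left singular vector
and by its first $k$ ones, respectively.
For small $r$, these spaces vary by less than $\theta/(100R)$ on balls
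of radius $10Rr$.

A point $y\in W_1$ is {\em useful} if there is $y'$, with
$d(y,y')\leq\tau r$, having the following property.
If $g$ is allowed, and $D'$ is a $k$-disc of radius $r/2$, centered
within $2\theta r$ of $y'$ and making an angle at most $\theta$ with
$F(y)$, then some iterate of $f(D')$ by $g$ meets $O$.
A point $x\in W_0$ is {\em valid} if there are $K$ useful points, at
mutual distances at least $10r$, which lie within $Rr$ of $x$ and within
$\theta r/4$ of the line $x+\ell(x)$.
These notions do not depend on any particular $g$.

\begin{claim}
Let $g$ be allowed, and let $D$ be an admissible $k$-disc of width
$\rho_*$ none of whose iterates by $g$ meets $O$.
Then some iterate of $D$ contains a disc $D^0$, centered at a valid
point $x$, which crosses $B(x,5Rr)$ making an angle at most
$\theta/(10R)$ with $F(x)$.
\end{claim}

\begin{proof}
No disc obtained from $D$ is terminal.
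So its arc contains uncountably many points which follow infinite chains
for $g$.
Chords of the arc are expanded, so only countably many of these points
can remain forever near the periodic points of small period.
Hence one of them enters $W_0$ at an arbitrarily late time.
We reset this time to $0$ and call the point $x$.
Let $D^0$ be the disc of definite radius around $x$ given by the chain.

The maps $g$ and $f$ agree near the last $N$ preimages of $x$.
The cones are contracted along them. So, if $N$ is large, in $B(x,5Rr)$
the disc $D^0$ and its arc make angles at most $\theta/(10R)$ with
$F(x)$ and $\ell(x)$. It remains to prove that $x$ is valid.

We now iterate $D^0$ by $f$.
Let $t_*$ be the first block time at which
$a_1(Df^{t_*}(x))\geq Cs/(Rr)$.
Apply Lemma \ref{l-track} with $j=0$, inductively in time.
Until $t_*$, the orbits of $x$ by $f$ and by $g$ remain within
$C\tau/R$ of each other.
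For large $R$ they therefore follow the same blocks.
So $f^{t_*}(D^0)$ contains an admissible disc $D_*$ of width $\rho_*$.
The preimage of its arc lies in the arc of $D^0$, within $Rr$ of $x$,
and has length at least $Rr/C$.

Consider the chains for $f$ starting at $D_*$.
Write $\alpha_t$ for $a_{k+1}(Df^t)$ on the preimage of a disc reached
at time $t$. By bounded distortion it is well defined up to a factor
$C$. There is $\kappa>0$, depending only on $f$ and $c_1$, such that a
disc reached at time $t$ is not terminal if
$\alpha_t\tau r\leq\kappa$.
Indeed, otherwise apply Lemma \ref{l-track} with $j=k$ to the $f$-orbit
ending at the point $z$ of (a), with all errors at most $2A\tau r$.
Then $\zeta\leq C\kappa$, so $g^t(D^0)$ meets $B(z,c_1)$.
This contradicts the hypothesis on $D$.

By (\ref{e-mult}), $\alpha_{t_*}r\to0$ as $r\to0$.
Thus we can follow all chains from $D_*$ for $\lceil\log_2(3K)\rceil$
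blocks. This gives at least $3K$ disjoint subarcs.
By Lemma \ref{l-dist}, their preimages at time $0$ have length at least
$c(K)Rr$, which exceeds $20r$ for large $R$.
So $K$ of these preimages are at mutual distances at least $10r$.
We will find a useful point in each of them.

Continue one chain from such a subarc. Stop at the first block time $T$
when either the disc is terminal or $\alpha_T\tau r$ exceeds a large
constant. Let $y$ be a point of the preimage of the last arc.
In both cases $\kappa<\alpha_T\tau r\leq C$.

In the first case take $z$ as in (a).
The preimage of the last disc has diameter at most $C/a_k(Df^T(y))$.
By (\ref{e-mult}) this is less than $\tau r$ when $r$ is small.
In the second case, thicken $D^0$ to a $(k+1)$-disc tangent to the cone.
Its image by $f^T$ contains an admissible $(k+1)$-disc of width $\rho'$
around the last arc. This disc is terminal, and we take $z$ in it.
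By bounded distortion its preimage has diameter at most
$C/\alpha_T\leq\tau r$.
In either case $y'=f^{-T}(z)$ is within $\tau r$ of $y$.

Let $g'$ be any allowed map and let $D'$ be as in the definition of a
useful point.
Apply Lemma \ref{l-track} along the orbit of $y'$, with the map $f$ at
the first step and $g'$ afterwards.
We have $e_0\leq2\theta r$, and $e_t=0$ for $1\leq t\leq N$ because $W$
is a tower. The other errors are at most $2A\tau r$. Hence
\[
\zeta\leq C\alpha_T\,r\,(\theta+\tau\mu^{-N})
\leq C(\theta/\tau+\mu^{-N}),
\]
where $\mu>1$ is the rate of growth along chains.
This is as small as we wish, by the choice of $\theta$ and $N$.
The distance allowed at time $0$ is $C\zeta/\alpha_T\ll r$, so the
radius of $D'$ is sufficient.
Thus an iterate of $f(D')$ by $g'$ meets $B(z,c_1)$, and a later one
meets $O$. So $y$ is useful, and the claim is proved.
\end{proof}

{\em The perturbation.}
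Say that a useful point $y$ {\em serves} a valid point $x$ if
$d(x,y)\leq4Rr$ and $y$ is within $\theta r$ of the plane $x+F(x)$.
We choose useful points one at a time, at mutual distances greater than
$4r$. As long as some valid point $x$ is not served by a chosen point,
we add one of its $K$ useful points.

Let us check that this is possible.
Consider the points already chosen which lie within $4r$ of one of these
$K$ points. Their projections to $F(x)^\perp$ lie in a ball of radius
$5r$.
If $y_1,y_2$ are two of them, and $y_2$ was added later for a valid
point $x_2$, then $d(x_2,y_1)\leq4Rr$ and $y_1$ does not serve $x_2$.
So $y_1$ is more than $\theta r$ away from $x_2+F(x_2)$, while $y_2$ is
within $\theta r/4$ of it.
Their projections are thus at least $\theta r/2$ apart.
There are therefore fewer than $K$ such points, and each excludes at
most one of the $K$ choices.
The process stops by compactness, and then every valid point is served.

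Let $h$ be supported in the disjoint balls $B(y,2r)$ around the chosen
points, and equal on $B(y,r)$ to the translation taking $y$ to $y'$.
We can take it $C\tau$-close to the identity in the $C^1$ topology, with
displacement at most $2\tau r$.
Then $g=f\circ h$ is allowed.

Suppose that an admissible $k$-disc of width $\rho_*$ has no iterate by
$g$ meeting $O$. Take $D^0$ and $x$ from the claim, and a chosen point
$y$ serving $x$.
The disc $D^0$ passes within $2\theta r$ of $y$.
So $h(D^0)$ contains a disc $D'$ as in the definition of a useful point.
Since $f(D')\subset g(D^0)$, some iterate of $D^0$ by $g$ meets $O$,
which is a contradiction.
Hence $g\in\cG_k(\delta)$. As $\cV$ can be taken arbitrarily small, the
proposition follows.
\qed

\end{document}
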